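\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Fr}{\mathcal F}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Xc}{\mathcal X}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}
\title{Finitely generated maximal subgroups of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a uniform lattice in $\mathrm{SO}_0(n,1)$, $\mathrm{PU}(n,1)$ or $\mathrm{PSp}(n,1)$, where $n$ exceeds an absolute constant. We prove that $\Gamma$ has a faithful, highly transitive action on an infinite set with finitely generated point stabilizers. In particular $\Gamma$ has a finitely generated maximal subgroup of infinite index which is dense in the pro-normal topology. This answers a question of Margulis and So\u{\i}fer for these lattices and disproves a conjecture of Gelander and Glasner.
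\end{abstract}
\maketitle

\section{Introduction}

Margulis and So\u{\i}fer \cite{MS} showed that a finitely generated linear group has maximal subgroups of infinite index unless it is virtually solvable. Their subgroups come from Zorn's lemma, and they asked whether such a subgroup can be finitely generated. So\u{\i}fer proposed lattices in simple Lie groups as the right setting for the question; see \cite{GSS,GM} and the survey \cite{GGS}. This paper answers it for every uniform lattice in all but finitely many adjoint simple Lie groups of rank one.

A related problem concerns the \emph{pro-normal topology}, whose basic open sets are the cosets of nontrivial normal subgroups. A proper subgroup $H<\Gamma$ is \emph{pro-dense} if it maps onto every proper quotient of $\Gamma$. Gelander and Glasner \cite{GG} constructed such subgroups, and conjectured that in a hyperbolic group they are never finitely generated (see \cite[\S1]{GSS}).

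Glasner, Souto and Storm \cite{GSS} settled both problems for lattices in $\mathrm{PSL}_2(\C)$. Using the tameness theorem, they showed that finitely generated subgroups are pro-normally closed, and are neither pro-dense nor maximal of infinite index. Minasyan \cite{Mi} obtained corresponding results for quasiconvex subgroups of hyperbolic groups. In high dimensions the opposite happens, in every uniform lattice. Recall that an action is \emph{highly transitive} if it is transitive on $k$-tuples of distinct points for every $k$.

\begin{thm}\label{thm:main}
There is a constant $n_0$ with the following property. Let $n\ge n_0$ and let $\Gamma$ be a uniform lattice in $\mathrm{SO}_0(n,1)$, $\mathrm{PU}(n,1)$ or $\mathrm{PSp}(n,1)$. Then $\Gamma$ has a finitely generated subgroup $H$ of infinite index such that the action of $\Gamma$ on $H\backslash\Gamma$ is faithful and highly transitive.
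\end{thm}

The lattice need not be arithmetic or cubulated, and in the quaternionic case it has property (T).

\begin{cor}\label{cor:max}
Every such lattice has a finitely generated subgroup of infinite index which is both maximal and pro-dense. In particular the conjecture of Gelander and Glasner is false.
\end{cor}
\begin{proof}
A point stabilizer $H$ of a $2$-transitive action is maximal. By faithfulness $H$ contains no nontrivial normal subgroup $N$, so $HN=\Gamma$. Finally, $\Gamma$ is hyperbolic.
\end{proof}

Without the condition on stabilizers, highly transitive actions of these groups were constructed by Chaynikov \cite{Ch} and by Hull and Osin \cite{HO}. It is observed in \cite[\S9]{GG} that the Rips construction \cite{Ri} yields some hyperbolic groups with finitely generated maximal subgroups of infinite index. Those groups are built for the purpose, and the actions are not faithful.

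The proof has three parts. In Section \ref{sec:cc} we place convex cocompact Rips groups inside an arbitrary uniform lattice. This extends Bowen's method for free groups \cite{Bo} to certain $2$-complexes, and its main tool is Agol's theorem \cite{Ag}. In Section \ref{sec:chains} we string the limit sets of these groups into chains in the sphere at infinity. In Section \ref{sec:fg} we perform a ping-pong construction of a highly transitive action, which adds infinitely many generators. A chain expresses each new generator through elements of finitely many fixed Rips groups. Since the construction is recursive, Higman's embedding method \cite{Hi} encloses all these elements in finitely generated subgroups, and we arrange that these subgroups take part in the ping-pong.

\section{Convex cocompact groups}\label{sec:cc}

Let $\K$ be the reals, the complex numbers or the quaternions, and let $G$ be $\mathrm{SO}_0(n,1)$, $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$, acting on $\K^{n,1}$. We write $\Sph$ for the sphere at infinity, and $\Lambda(K)$, $\Omega(K)$ for the limit set and the domain of discontinuity of a discrete group $K$.

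An \emph{octagonal complex} is a finite $2$-complex whose edges are labelled even or odd, whose $2$-cells are octagons with sides of alternating parity, and whose vertex links have no multiple edges. Its odd edges form a graph $Y^\odd$. With regular right-angled hyperbolic octagons the complex is locally CAT$(-1)$, and $Y^\odd$ is locally convex. Cutting each octagon into eight squares gives a nonpositively curved square complex, so the following theorem applies.

\begin{thm}[Agol \cite{Ag}, Haglund--Wise \cite{HW}]\label{thm:agol}
If a hyperbolic group acts properly and cocompactly on a CAT$(0)$ cube complex, then its quasiconvex subgroups are separable.
\end{thm}

For $N\ge4$ let $V$ be the real vector space with basis $\alpha_1,\dots,\alpha_N$ and form $\langle\alpha_i,\alpha_i\rangle=1$, $\langle\alpha_i,\alpha_j\rangle=-1/\sqrt2$. It has signature $(N-1,1)$, and $o=\sum\alpha_i$ is timelike. The reflections $r_i$ in the $\alpha_i$ generate the Coxeter group $\mathcal W=\langle r_i\mid r_i^2,(r_ir_j)^4\rangle$. It acts on the hyperbolic space of $V$ with a finite sided fundamental polyhedron. Any two walls meet in the interior and no three meet even at infinity, so there are no cusps and $\mathcal W$ is convex cocompact.

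\begin{lem}\label{lem:rips}
Let $Q$ be a finitely presented group and $\F<Q$ a free subgroup of rank two. There is a connected octagonal complex $Y$ with the following properties.
\begin{enumerate}
\item There is a homomorphism $\phi:\pi_1Y\to Q$ with finitely generated kernel and image of finite index, which embeds a nonabelian subgroup $F_0<\pi_1Y^\odd$ in $\F$.
\item The edges can be colored by $1,\dots,N$ so that edges at a vertex have distinct colors, each octagon has two colors, and reading colors defines a quasi-isometric embedding $\rho_0:\pi_1Y\to\mathcal W$.
\end{enumerate}
\end{lem}
\begin{proof}
We use a variant of Wise's Rips construction \cite{Wi}. Present $Q$ with generators $x_q$, including a basis of $\F$, and relators of length three. Take even letters $X_q,a_1,\dots,a_k$ and odd letters $Z_q,b_1,\dots,b_k$. Impose the relators
$$X_q^{\pm1}b_iX_q^{\mp1}{*}^5,\qquad Z_q^{\pm1}a_iZ_q^{\mp1}{*}^5,\qquad X_q^{\pm1}Z_q^{\mp1}{*}^6,$$
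and $X{*}X'{*}X''{*}^3$ for each relator $xx'x''$ of $Q$. Here every $*$ is a new auxiliary letter of the required parity. For each auxiliary letter $c$ impose a relator $cw_c$, where $w_c$ is a positive alternating word of length seven in the $a_i,b_i$. There are $O(k)$ auxiliary letters, and an Euler circuit of the complete bipartite directed graph on the $a_i,b_i$ has length $2k^2$. So for large $k$ the $w_c$ can be chosen with no repeated two-letter subword, and the presentation complex is octagonal.

The subgroup $A=\langle a_i,b_i\rangle$ contains the auxiliary letters, and $X_q\in AZ_q\cap Z_qA$. The first two families of relators now show that $A$ is normal. The quotient is $Q$, and two of the $Z_q$ generate $F_0$. Thus (1) holds, and it persists in finite covers.

Consider the equivalence relation on edges generated by being sides of equal parity of one octagon. In the universal cover, take a class and attach to its edges the octagons containing them. The resulting complex maps locally isometrically, so it embeds as a convex subcomplex, the \emph{carrier} of the class. Each of its vertices lies on exactly one edge of the class. Stabilizers of classes are quasiconvex. By Theorem \ref{thm:agol} there is a finite cover $Y$ in which distinct lifts of one class have disjoint carriers, not joined by an edge. Color the edges of $Y$ by their classes.

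Let $e_1e_2e_3$ be a reduced path in $\widetilde Y$ with $e_1,e_3$ of the same color. Then $e_1,e_3$ are in the same class, $e_2$ lies in its carrier by convexity, and the path runs along an octagon. A corner determines its octagon, so a reduced two-colored path of length four is half of an octagon. Hence a braid move on the color word of a geodesic edge path gives the color word of another geodesic, and never creates two equal adjacent letters. By Tits' solution of the word problem \cite[Theorem 3.4.2]{Da} these words are reduced in $\mathcal W$. This proves (2).
\end{proof}

Part (2) is modelled on \cite{HW}; see also \cite{Ka}. Fix $Y$ and $N$, and assume from now on that $n\ge4N$.

Let $\Fr$ be a $G$-orbit of isometric embeddings $V\otimes\K\to\K^{n,1}$, whose elements we call \emph{frames}. Stabilizers are compact, so $\Fr$ has an invariant Riemannian metric and measure $\mu$. The group $\mathcal W$ acts on the right, preserving $\mu$. Adjoints are taken with respect to the indefinite forms. Two frames $x,y$ are close when $x^*y$ is close to $1$.

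In the rest of this section $\Gamma<G$ is a torsion free uniform lattice. Let $Z$ be a complex with a combinatorial map to $Y$. An \emph{$\varepsilon$-marking} of $Z$ is a principal $\Gamma$-covering $Z^\Gamma\to Z$ and an equivariant map $x$ from its vertices to $\Fr$, such that $d(x(v)r_i,x(v'))<\varepsilon$ for every edge $vv'$ of color $i$. If $Z$ is connected, a marking has a holonomy $\rho:\pi_1Z\to\Gamma$.

\begin{prop}\label{prop:perturb}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\Theta$ be a finite graph, immersed in $Y^\odd$, with a $\delta$-marking. Then there are finite covers $Y'\to Y$ and $\Theta'\to\Theta$, an $\varepsilon$-marking of $Y'$, and a lift $\Theta'\to Y'$ covered by a map of $\Gamma$-coverings which changes frames by less than $\varepsilon$.
\end{prop}

We will first mark a cover of $Y^\odd$, and then attach even edges and octagons. The two lemmas below ensure that the numbers of octagons along an even edge match exactly.

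Orient the even edges. For frames $y,y'$ at the ends of an even edge of color $a$, put $\theta(y,y')=y^*y'r_a$. In an octagon with even color $a$ and odd color $b$, denote the odd sides by $v_j^-v_j^+$, $j\in\Z/4$. Let $h_j^\pm\in\langle r_a,r_b\rangle$ be read along the boundary from $v_1^-$ to $v_j^\pm$. A quadruple $(x_j)\in\Fr^4$ assigns the frame $x_jh_j^\pm$ to $v_j^\pm$. Its six \emph{blocks} are the values of $\theta$ on the four even sides, together with $x_1^*x_3$ and $x_2^*x_4$. They are linear coordinates for the Gram matrix $(x_i^*x_j)$.

\begin{lem}\label{lem:gram}
There are operators $\theta_a$, arbitrarily close to $1$, such that each octagon of even color $a$ has a quadruple of frames with linearly independent images for which $\theta=\theta_a$ on all four even sides.
\end{lem}
\begin{proof}
Identify symmetric forms on $V$ with self-adjoint operators. We first find an $r_b$-invariant positive definite form $A$ such that $S_a=A+r_aAr_a$ does not depend on $b$. Let $P$ be the span of $\alpha_a,\alpha_b,o$. It has an orthogonal basis $\alpha_a,m,m'$, with $m\in E=\operatorname{span}(\alpha_a,o)$ and $m'$ a unit vector. Since $\alpha_b\notin\alpha_a^\perp$, the projections of $m,m'$ to $P\cap\alpha_b^\perp$ are independent. So there is a positive definite form $A$ on $P$ which makes $\alpha_b$ orthogonal to $P\cap\alpha_b^\perp$ and has $A(m,m')=0$. Extend it by $A(m',m')\langle\cdot,\cdot\rangle$ on $P^\perp$, and transport this choice to all pairs of colors by permuting the basis of $V$. Then $S_a$ is the sum of a fixed form on $E$ and a fixed multiple of $\langle\cdot,\cdot\rangle$ on $E^\perp$, as required.

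Put $\theta_a=1-\kappa S_a/2$ and $A_j=h_j^\pm A(h_j^\pm)^{-1}$. Note that $\theta_a$ is self-adjoint and commutes with $r_a$, so orientations are irrelevant. The matrix with diagonal entries $1$ and other entries $1-\kappa(A_i+A_j)/2$ has the required blocks. As a form on $V^4$ it is
$$\langle v,v\rangle-\kappa\sum_jA_j(v_j,v)+\kappa\sum_jA_j(v_j,v_j),\qquad v=\sum_jv_j.$$
This is positive definite on $\{v=0\}$, with Schur complement $\langle v,v\rangle+O(\kappa)$. For small $\kappa>0$ it has signature $(4N-1,1)$, so it embeds in $\K^{n,1}$.
\end{proof}

Measure each block by its Euclidean distance from its value in Lemma \ref{lem:gram}, and call this its \emph{size}. Rescale so that all blocks of size at most $2$ give Gram matrices of the same signature, and so that the corresponding even edges have error much less than $\varepsilon$. In this region the blocks define a submersion on $\Fr^4$ whose fibers are $G$-orbits, by Witt's theorem.

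A \emph{$\delta_1$-partition} assigns to each vertex of $Y$ a $\Gamma$-invariant Borel partition of $\Fr$, modulo null sets, into finitely many orbits of cells of diameter at most $\delta_1$.

\begin{lem}\label{lem:round}
For every $\delta_1$-partition with $\delta_1$ small enough, there are nonnegative $\Gamma$-invariant densities $w_e'$ on $\Fr^2$, one for each even edge $e$, and $\nu_P'$ on $\Fr^4$, one for each octagon $P$, such that:
\begin{enumerate}
\item $w'_e$ is constant on products of cells, has both marginals equal to $5\mu$, and is supported on pairs of size less than $2$;
\item the marginal of $\nu'_P$ on each even side $e$ of $P$ is $w'_e$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\lambda_r$ be a continuous probability density on the space of blocks, positive exactly on sizes less than $r$. Prescribing independent laws for the six blocks, and the law $\mu$ for $x_1$, defines a continuous $G$-invariant density on $\Fr^4$. Every $x_j$ then has law $\mu$, as one sees by comparing total masses modulo $\Gamma$. The marginal on an even side depends only on the law of its block. Let $\nu_0$ have all six laws $\lambda_r$, where $r\in(1/2,1)$ will be fixed shortly. For $1\le j\le4$ let $\nu_j$ have law $\lambda_1$ on the $j$th even side and $\lambda_{1/2}$ on the other five blocks. The marginal $w_e$ of $\nu=\nu_0+\dots+\nu_4$ on $e$ corresponds to $\lambda_r+\lambda_1+3\lambda_{1/2}$, so it does not depend on $P$. Let $w_e'$ be its average over products of cells. Then (1) holds and $w_e'-w_e\to0$ uniformly as $\delta_1\to0$.

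We correct $\nu$ one side at a time. Write a quadruple as $(x,y,z)$, where $x,y$ adjoin the $j$th even side $e$, and factor $\nu_j=u_j(x,y)\pi(z|x,y)$. The conditional density $\pi$ is defined and continuous for all pairs of size less than $2$.

Fix $x_0$. The set of $y_0$ with $(x_0,y_0)$ of size at most $1$ is compact and connected, being a bundle of Stiefel manifolds over a ball. For each such $y_0$, small displacements of $x_0$ and of $y_0$ give $x',y'$ such that $(x',y_0)$, $(x_0,y')$ and $(x',y')$ have size less than $1$. By compactness we obtain a neighborhood $X_0$ of $x_0$, a finite open cover $\{Y_\alpha\}$ of this set with connected nerve, continuous probability densities $p_\alpha,q_\alpha$, and $r_0<1$, with the following property. If $x\in X_0$, $y\in Y_\alpha$ and $\pi(z|x,y)>0$, then replacing $x$ by a point of $\operatorname{supp}p_\alpha$, or $y$ by a point of $\operatorname{supp}q_\alpha$, or both, makes all six sizes at most $r_0$. Do the same with $x,y$ interchanged, and for all sides of all octagons. These choices do not involve $r$. Fix $r$ larger than all the $r_0$.

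Averaging first in $x$ and then in $y$, write $w'_e-w_e$ as a sum of functions $\sigma$, one for each cell at either end of $e$. Each is uniformly small and has both marginals zero. Consider the one supported on $x\in c$, and translate the above data by an element of $G$ so that $x_0\in c\subset X_0$, equivariantly under $\Gamma$. We can write $\sigma=\sum\sigma_\alpha$, where $\sigma_\alpha$ is supported in $c\times Y_\alpha$, has both marginals zero, and is $O(\|\sigma\|_\infty)$. Indeed, a partition of unity in $y$ preserves the vanishing of the $x$-integrals. The $y$-integrals are then moved to the root of a spanning tree of the nerve, using fixed probability densities on the overlaps.

Put $f_\alpha=\sigma_\alpha\pi$, and define operators $I_\alpha f=p_\alpha(x)\int f\,dx$ and $J_\alpha f=q_\alpha(y)\int f\,dy$. The function
$$(1-I_\alpha)(1-J_\alpha)f_\alpha$$
has marginal $\sigma_\alpha$ on $e$. Its marginals on the other three even sides vanish, since each of them omits $x$ or $y$. Adding all these functions to $\nu$ gives $\nu'_P$ satisfying (2).

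It remains to check positivity. The terms $f_\alpha$ for the $j$th side, together with $\nu_j$, add up to $(u_j+w'_e-w_e)\pi$. This is nonnegative, because $u_j$ is bounded below on sizes at most $r$, and $u_j=w_e$ on larger sizes. The terms involving $I_\alpha$ or $J_\alpha$ have uniformly small sum, since a point lies in one cell and the cells within a bounded distance have bounded total volume. They are supported where all sizes are at most $r_0$, and there $\nu_0$ is bounded below.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perturb}]
Take $\delta\ll\delta_1\ll\varepsilon$. For each edge $vv'$ of $\Theta^\Gamma$, of color $b$, choose equivariantly a tiny generic open set $O$ near $x(v)$. Assign $O$ to $v$ and $Or_b$ to $v'$. Choose a $\delta_1$-partition in which the sets assigned to each vertex make up a cell of its own.

For an odd edge of $Y$, of color $b$, and cells $c,c'$ at its ends, give $c$ the weight $\mu(c)$ and the pair the weight $\mu(c\cap c'r_b)$. The weight of a cell is the sum of the weights of its pairs over any given edge. As in \cite{Bo}, a $\Gamma$-invariant solution of these equations in nonnegative integers gives a marked finite cover of $Y^\odd$: take that many vertices and edges, and mark each vertex by a point of its cell. Our solution is a positive combination $\sum s_im_i$ of integer solutions with the same support. Let $Z$ be the disjoint union of the corresponding covers, and give the vertices and edges of the $i$th one the weight $s=s_i$. By the choice of cells we can arrange that $\Theta$ lifts to $Z$.

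An edge $f$ of $Z^\Gamma$ from $c$ to $c'$ has an associated set $A_f=c\cap c'r_b$. Give a quadruple $(f_j)$ of edges lying over the odd sides of $P$ the weight
$$\nu'_P\Big(\prod_jA_{f_j}(h_j^-)^{-1}\Big)\prod_j\frac{s(f_j)}{\mu(A_{f_j})}.$$
Let $z,z'$ be vertices over the ends of an even side $e$, with cells $c,c'$. The quadruples containing $z,z'$ have total weight $w'_e(c,c')s(z)s(z')$, independently of $P$. Its sum over $z'$ is $5s(z)$, and its sum over $z$ is $5s(z')$. So we have solved the system
$$\sum_{(f_j)\ni z,z'}n_P(f_1,\dots,f_4)=n_e(z,z'),\qquad\sum_{z'}n_e(z,z')=n(z),\qquad\sum_zn_e(z,z')=n(z'),$$
with $n(z)$ positive and constant along edges. Modulo $\Gamma$ this is a finite homogeneous system with integer coefficients. Take a nonnegative integer solution with the same support. Attach $n_e(z,z')$ even edges and $n_P(f_1,\dots,f_4)$ octagons to $Z^\Gamma$, equivariantly, so that each even edge over $e$ gets exactly one octagon over each octagon at $e$. The quotient $\widehat Y$ is $\varepsilon$-marked. It is octagonal, because two corners with the same pair of edges lie over the same corner of $Y$ and hence coincide.

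The map $\widehat Y\to Y$ is not yet a covering. Over an even edge $e$ there is a set $E(z,e)$ of $n(z)$ edges at $z$. Let $f=zz'$ be an odd edge lying over a side of $P$ with adjacent sides $e,e'$. The octagons over $P$ along $f$ define a bijection $E(z,e)\to E(z',e')$. These bijections are the edges of a finite graph $C$ with vertices $(z,e)$, and they give a finite monodromy representation on each component of $C$. The map $C\to Z$ is an immersion, since links in $Y$ have no multiple edges. So the kernels of the monodromy are quasiconvex subgroups of the fundamental groups of the components of $\widehat Y$. By Theorem \ref{thm:agol}, after replacing $\widehat Y$ by a finite regular cover, all the monodromy is trivial. (This use of separability follows Haglund \cite{Ha}.)

Now number each $E(z,e)$ by $1,\dots,n(z)$, compatibly with the bijections. Replace each component of $Z$ by $n(z)$ copies, and attach each end of an even edge to the copy with its number. The octagons lift, and the result $Y'$ is a covering of $Y$. It inherits the marking, and a finite cover of $\Theta$ lifts to it.
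\end{proof}

\section{Chains of limit sets}\label{sec:chains}

Let $\Gamma$ be as in Theorem \ref{thm:main}, with $n\ge4N$. We use the same letters for elements of $G$ and their images in the adjoint group. By local rigidity \cite[Ch.~VI, VII]{Ra} we may assume that $\Gamma$ has algebraic matrix entries. Regard $\Sph$ as the unit sphere of $\K^n$. A \emph{rational set} $C\subset\Sph$ is a finite union of closed round balls with rational centers and radii, and $C^\circ$ is the union of their interiors.

We begin with a model chain. Choose $t,t'\in F_0$ with disjoint axes in the universal cover of $Y^\odd$, such that the axes $\mathbb A,\mathbb A'$ of $\rho_0(t),\rho_0(t')$ are far apart. Write the boundary of real hyperbolic $n$-space, a subset of $\Sph$, as $(\R\times\R^{n-2})\cup\{\zeta\}$. Choose a real frame $\iota$ taking the sphere at infinity of $V$ to a round sphere $\Sigma$ centered at $(1/2,0)$, so that the ends of $\mathbb A,\mathbb A'$ are $(0,\pm v)$ and $(1,\pm v')$. Here $|v|=|v'|$ is small, so $\Sigma$ has radius less than $1$, and the angle between $v,v'$ is at most $\pi/2$.

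Let $\R\times\Pi$ be the affine span of $\Sigma$. There is a rotation $\omega$ of $\R^{n-2}$ of order three with $\omega v=v'$ and $\Pi\cap\omega\Pi=\R v'$. Namely, let $\omega$ permute an equiangular triple $v,v',v''$ and three orthogonal copies of the rest of $\Pi$. Let $n_s$ be translation along the first coordinate, and put $u=n_1\omega\in G$. Then
$$u\mathbb A=\mathbb A',\qquad u^{-1}\Sigma\cap\Sigma=\partial\mathbb A,\qquad u^j\Sigma\cap\Sigma=\emptyset\quad(|j|\ge2).$$
Fix compact neighborhoods $\Bc\subset\operatorname{int}\Bc^+$ of $\Sigma$ in $\Sph\setminus\{\zeta\}$ with $u^j\Bc^+\cap\Bc^+=\emptyset$ for $|j|\ge2$.

Let $\Uc$ be a small bounded neighborhood of $1\in G$. We require that if $g$ is a product of $j\le2$ elements of $u\Uc$, then $g^{\pm1}\Bc\subset u^{\pm j}\Bc^+$. Choose a symmetric neighborhood $\Uc_1$ with $\Uc_1u\,\Uc_1^2\subset u\Uc$ and $\Uc_1\Bc\subset\Bc^+$. Axes of elements of $\Gamma$ are dense among geodesics. So there is a finite set $\Xc$ with $\Gamma\Xc\Uc_1$ the whole group, such that $x\mathbb A$ is such an axis for each $x\in\Xc$.

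A \emph{step} is a triple $e=(x,s_e,x')\in\Xc\times\Gamma\times\Xc$ with $x^{-1}s_ex'\in u\Uc$. A step $e'$ \emph{follows} $e$ if it begins with $x'$. There are finitely many steps, and each has a predecessor and a successor.

\begin{prop}\label{prop:steps}
If $\Uc$ is small enough, there are loxodromic $\tau_x\in\Gamma$ with axes $x\mathbb A$, and for each step $e=(x,s_e,x')$ a torsion free convex cocompact group $K_e<\Gamma$ with $\dim\Lambda(K_e)\le1$ and a rational set $C_e\subset\Omega(K_e)$, such that:
\begin{enumerate}
\item $\tau_x$ and $s_e\tau_{x'}s_e^{-1}$ freely generate a subgroup $F_e<K_e$;
\item there is $\phi_e:K_e\to Q$, with finitely generated kernel and image of finite index, which embeds $F_e$ in $\F$;
\item $F_eC_e^\circ$ is connected, and $kC_e\cap C_e=\emptyset$ for $k\in K_e\setminus F_e$;
\item the set $U_e=\Sph\setminus F_eC_e^\circ$ is contained in $x\Bc$;
\item if $e'$ follows $e$, then $s_e^{-1}U_e\cap U_{e'}=x'\partial\mathbb A$.
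\end{enumerate}
\end{prop}
\begin{proof}
Work in a torsion free normal subgroup of finite index in the preimage of $\Gamma$ in $G$. Let $\psi_s$ be the transvections along $\mathbb A$. Taking powers, choose $\tau_x=x\psi_Lm_xx^{-1}$ with $L=L_x$ large and rotational part $m_x$ very close to $1$. Call the elements $\tau_x^ix\psi_s$, with $i\in\Z$ and $0\le s\le L$, the \emph{positions along $x\mathbb A$}.

Fix a step. The core $\Theta$ of the cover of $Y^\odd$ belonging to $\langle t^a,t'^b\rangle$ consists of two circles joined by a fixed path. We mark it as follows. A vertex $v$ of $\widetilde Y$ has a model frame $\iota\rho_0(v)$, obtained by reading colors from the base point. On the fixed path use $x\iota\rho_0(v)$. On one period of the axis of $t^a$ use $xm_x^i\iota\rho_0(v)$, where the projection of $\iota\rho_0(v)o$ to $\mathbb A$ has coordinate in $[iL,(i+1)L)$. By recurrence we can choose $a$ so that $\rho_0(t)^a$ has rotational part near $1$ and translation length near a multiple of $L$. The circle then closes up with a small error, and its holonomy is a nontrivial power of $\tau_x$. Treat the second circle in the same way, using $s_ex'm_{x'}^iu^{-1}\iota\rho_0(v)$. If $\Uc$ and the $m_x$ are small enough, this is a $\delta$-marking.

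Apply Proposition \ref{prop:perturb}, pass to components, and let $K_e$ be the image of the holonomy $\rho$ of $Y'$. Over long stretches, the marked image of a geodesic of $\widetilde Y$ is close to a translate of its image in the model. We apply the local-to-global principle for quasigeodesics (compare \cite[Theorem 1.3]{Bo}). For small $\varepsilon$ it shows that $\rho$ is injective and convex cocompact. It also shows that, seen from any vertex, $\Lambda(K_e)$ lies uniformly close to the image of the sphere of $V$ under the frame at that vertex. Apply this along the two axes. It follows that $g^{-1}\Lambda(K_e)$ lies close to $\Sigma$ for every position $g$ along $x\mathbb A$, and that $g^{-1}s_e^{-1}\Lambda(K_e)$ lies close to $u^{-1}\Sigma$ for every position $g$ along $x'\mathbb A$. The closeness depends only on $\varepsilon,t,t'$.

In particular $\Lambda(K_e)\subset x\operatorname{int}\Bc$. If $e'$ follows $e$, then $s_e^{-1}\Lambda(K_e)\cap\Lambda(K_{e'})=x'\partial\mathbb A$. Indeed, for any other point $\xi$ of the intersection, there is a position $g$ such that $g^{-1}\xi$ projects to the origin of $\mathbb A$. The points with this projection form a compact set, and none of them is close to both $\Sigma$ and $u^{-1}\Sigma$.

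Replace the $\tau_x$ by powers to get (1), and put $\phi_e=\phi\rho^{-1}$ to get (2). Since $Y'$ is an aspherical $2$-complex, $\dim\Lambda(K_e)\le1$ by \cite{BM}, and so $\Omega(K_e)$ is connected. Let $C_e$ run through an exhaustion of $\Omega(K_e)$ with $C_e^\circ$ connected. The sets $U_e$ decrease to $\Lambda(K_e)$. Eventually $F_eC_e^\circ$ is connected and (4) holds. So does (5), because $\langle\tau_{x'}\rangle$ acts cocompactly on $\Sph\setminus x'\partial\mathbb A$. Finally $F_e$ is separable by Theorem \ref{thm:agol}, so we get (3) by passing to a finite index subgroup of $K_e$ containing $F_e$.
\end{proof}

A \emph{site} of type $e$ is a pair $(e,cF_e)$ with $c\in\Gamma$. If $e'=(x,s_{e'},x')$ follows $e$, a \emph{line} of type $(e,e')$ is a triple $(e,e',c\langle\tau_x\rangle)$. Its two sites are $(e,cs_e^{-1}F_e)$ and $(e',cF_{e'})$. Its forward and backward \emph{ends} are the fixed points of $c\tau_xc^{-1}$. By (1) and (5), a line is determined by its two sites. The group $\Gamma$ acts on sites and lines on the left.

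\begin{defn}\label{def:conf}
A \emph{configuration} consists of a convex cocompact free group $D<\Gamma$, possibly trivial, a nonempty finite union of $D$-orbits of lines, their sites, and a $D$-equivariant choice of a closed set $U(\sigma)$ for each of these sites $\sigma=(e,cF_e)$, such that:
\begin{enumerate}
\item $c\Lambda(K_e)\subset U(\sigma)\subset cU_e$, and $\Phi(\sigma)=\Sph\setminus U(\sigma)$ is connected;
\item the sets $U(\sigma)$ are locally finite in $\Omega(D)$, and the ends of the lines lie in $\Omega(D)$;
\item two sets $U(\sigma),U(\sigma')$ meet only if $\sigma,\sigma'$ are the sites of a line, and no three have a common point.
\end{enumerate}
Its \emph{free region} is the open set $O=\Omega(D)\setminus\bigcup U(\sigma)$.
\end{defn}

By (2), $D$ acts freely on the lines of the configuration.

\begin{lem}\label{lem:free}
The set $O$ is connected. A connected open set disjoint from $O$ lies in a single $U(\sigma)$. If $\gamma\in\Gamma$ stabilizes a line of the configuration, then $\gamma O\cap O\ne\emptyset$.
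\end{lem}
\begin{proof}
The union $Z$ of $\Lambda(D)$ and the set of ends is compact and zero-dimensional. Outside $Z$ the sets $U(\sigma)$ are disjoint, closed and locally finite. Since $Z$ disconnects no open set, the second assertion follows. Let $d=\dim\Sph\ge3$. Then
$$\check H^{d-1}(\Sph\setminus O)=\bigoplus_\sigma H_c^{d-1}(U(\sigma)\setminus Z)=\bigoplus_\sigma\check H^{d-1}(U(\sigma)).$$
By Alexander duality the right side vanishes and $O$ is connected.

For a line, the two sets $cU_e$ of its sites meet only at its ends, so they do not cover $\Sph$. Their complement is invariant under the stabilizer of the line, and near an end it is contained in $O$. This gives the last assertion.
\end{proof}

There are two ways to enlarge a configuration. For the first, let $\Delta_i^\pm\subset\Omega(D)$ be finitely many closed topological balls, all of whose $D$-translates are pairwise disjoint. Let $g_i\in\Gamma$ map $\Sph\setminus\operatorname{int}\Delta_i^-$ onto $\Delta_i^+$. We call $g_i$ a \emph{handle} if $\Delta_i^\pm\subset O$. We call it a \emph{splice} if there are lines $\ell_i^\pm$ of the configuration such that:
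\begin{itemize}
\item $g_i\ell_i^-=\ell_i^+$;
\item $\Delta_i^-$ is a neighborhood of the backward end of $\ell_i^-$, and $\Delta_i^+$ of the forward end of $\ell_i^+$;
\item each of these balls contains no other end, and meets $U(\sigma)$ only for the two sites of its line.
\end{itemize}
Given two lines of the same type in different orbits, with cosets $c^\pm\langle\tau_x\rangle$, the element $c^+\tau_x^M(c^-)^{-1}$ is a splice for all large $M$.

\begin{lem}\label{lem:glue}
Suppose each $g_i$ is a handle or a splice, and the splices join the $D$-orbits of lines into paths, without cycles. Let $D'=\langle D,g_i\rangle$. The $D'$-translates of the old lines form a configuration, with
$$U'(\sigma)=\bigcap\{wU(\sigma_0):w\in D',\ \sigma_0\text{ an old site},\ w\sigma_0=\sigma\}.$$
If $w\in D'$ carries one old site to another, it does so as a product of elements of $D$ and splices or their inverses, each splice being applied to a site of its line.
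\end{lem}
\begin{proof}
Call the sets $d\Delta_i^\pm$, $d\in D$, the balls, and let $\mathcal D$ be the complement of their interiors. By Klein's combination theorem $D'$ is the free product of $D$ and the $\langle g_i\rangle$, and is convex cocompact. Every point outside $D'\mathcal D$ lies in a nested sequence of $D'$-translates of balls with diameters tending to zero.

Let $w\in D'$ be a reduced word ending in $g_i^{\pm1}$, and let $\sigma_0$ be an old site. Either this last letter is a splice applied to a site of its line, and so carries $\sigma_0$ to an old site, or $U(\sigma_0)$ misses $\Delta_i^\mp$ and $wU(\sigma_0)$ lies in the interior of a ball. No ball contains the limit set $c\Lambda(K_e)$ of an old site, since a limit set meeting the ball contains both ends of its line. By induction on $w$ we obtain the last assertion, and also:
\begin{equation}\label{eq:ball}
\text{if $\sigma$ is not old, then $U'(\sigma)$ lies in the interior of a ball.}
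\end{equation}

Condition (1) of Definition \ref{def:conf} is clear. By \eqref{eq:ball}, local finiteness is inherited, and so is (3) at points of $D'\mathcal D$. As there are no cycles, each end is $D'$-equivalent to an old end lying in no ball. This proves (2). Finally suppose that a point of $U'(\sigma)\cap U'(\sigma')$ lies in a nested sequence $w_k\Delta^{(k)}$. For large $k$, \eqref{eq:ball} shows that $w_k^{-1}\sigma$ and $w_k^{-1}\sigma'$ are old, so they are the sites of the line of $\Delta^{(k)}$. The point is then an end, and ends lie in $D'\mathcal D$.
\end{proof}

A \emph{chain} is a sequence of sites $\sigma_j=(e_j,c_jF_{e_j})$ in which $e_{j+1}$ follows $e_j$ and $c_{j+1}=c_js_{e_j}$. Consecutive sites are the sites of a line. If $e_j$ begins with $x_j$, put $f_j=c_jx_j$. Thus chains arise from sequences in $\Gamma\Xc$ with $f_{j+1}\in f_ju\Uc$, and the set $U_j=c_jU_{e_j}$ lies in $f_j\Bc$.

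\begin{lem}\label{lem:chain}
Let $\ell$ be a line of a configuration and $h\in D$. There is a chain $\sigma_{-1},\dots,\sigma_l$, with $l\ge4$, whose first line is $\ell$ and whose last line is $h\ell$, with the following property. The sets $dU_j$, for $d\in D$ and $1\le j\le l-2$, lie in $\Omega(D)$ and are disjoint from each other and from the old sets $U(\sigma)$, except for consecutive members of a translate of the chain.
\end{lem}

Adding the $D$-translates of such a chain, with $U(\sigma_j)=U_j$ for the new sites, clearly gives a configuration.

\begin{proof}
We first build two half-infinite chains. Take a ball about the forward end of $\ell$, lying in $\Omega(D)$ and disjoint from its translates, which meets $U(\sigma)$ only for the sites of $\ell$. A representative $c_0$ of $\ell$ determines $f_{-1},f_0,f_1$. Put $g=f_1u^{-1}$. The compact set
$$E_+=\{g\zeta\}\cup\bigcup_{j\ge1}gu^j\Bc^+$$
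misses $gu^{-1}\Bc^+\supset U_{-1}$, and so misses the ends of $\ell$. Multiplying $c_0$ by a high power of $\tau_{x_0}$, we may assume that $E_+$ lies in the ball. For $j\ge2$ choose $f_j\in\Gamma\Xc\cap gu^j\Uc_1$. This gives a chain starting at $\ell$, with $U_j\subset gu^j\Bc^+$, which converges to $g\zeta\in O$.

In the same way, let $g'=f_{l-1}$ be determined by a representative of $h\ell$, and round the elements $g'u^{-j}$ to get a chain coming from $g'\zeta$ and ending at $h\ell$. Using a much higher power, we make the $D$-orbits of $E_+$ and the corresponding set $E_-$ disjoint. Both half-chains have the required disjointness. Let $O'$ be obtained from $O$ by removing the $D$-translates of their sets $U_j$ and of $g\zeta,g'\zeta$. The proof of Lemma \ref{lem:free}, with these points added to $Z$, shows that $O'$ is connected.

Let $a_r$ be the dilation by $r$ fixing $0$ and $\zeta$. Let $\jmath$ be $z\mapsto-1/z$ in the copy of $\mathrm{PSL}_2(\R)$ containing the $n_s$ and $a_r$. A direct computation gives
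\begin{equation}\label{eq:sl2}
n_{-j}\,\jmath\,n_{-1/j}\,a_{1/j^2}\longrightarrow1\qquad(|j|\to\infty).
\end{equation}
The arcs $g\jmath n_s0$ and $g'\jmath n_{-s}0$, for small $s>0$, lie in $O'$ and issue from $g\zeta$ and $g'\zeta$. Join them within $O'$ to form a smooth regular horizontal arc which embeds in $O/D$.

For $\K=\R$ every arc is horizontal, and this is general position. Otherwise use horospherical coordinates $\K^{n-1}\times\operatorname{Im}\K$. The projection $z$ of a horizontal arc to $\K^{n-1}$ is arbitrary. Its other coordinate is a multiple of $\int\operatorname{Im}\langle z,dz\rangle$, which can be adjusted by inserting small loops in $z$. So any path can be approximated by a horizontal one. Moreover a short subarc can be changed, keeping its ends, so that its projection is embedded and avoids the projections of finitely many other arcs.

The group $G$ is transitive on nonzero horizontal vectors, with connected stabilizers. So the arc is $c([0,L])0$ for a smooth $c:[-1,L+1]\to G$ with
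$$c^{-1}\dot c\in\dot n_0+\mathfrak p,$$
where $\mathfrak p$ is the Lie algebra of the stabilizer of $0$. We may take $c(s)=g\jmath n_s$ for $s\le0$ and $c(L+s)=g'\jmath n_s$ for $s\ge0$. Since $\operatorname{Ad}(a_r^{-1})$ is bounded on $\mathfrak p$ for $r\le1$, and multiplies $\dot n_0$ by $1/r$, we have uniformly
\begin{equation}\label{eq:ode}
a_r^{-1}c(s)^{-1}c(s+r)a_r\longrightarrow n_1\qquad(r\to0).
\end{equation}

For large $J$ subdivide $[-1,L+1]$ by points $s_1<\dots<s_{l-2}$ as follows. Use $s_j=-1/j$ and $s_{l-1-j}=L+1/j$ for $j\le J$, and equal steps of size $(1+o(1))J^{-2}$ in between. Choose the number of steps so that $3$ divides $l-1$. Let $r_j=s_{j+1}-s_j$. Put $g_j=gu^j$ and $g_{l-1-j}=g'u^{-j}$ for $j\le J$, and $g_j=c(s_j)a_{r_j}\omega^j$ in between. By \eqref{eq:sl2} and \eqref{eq:ode}, $g_j^{-1}g_{j+1}\to u$ uniformly as $J\to\infty$. Rounding the middle terms to $\Gamma\Xc$ joins the two half-chains into one, with $U_j\subset g_j\Bc^+$.

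It remains to check disjointness. Consider first the indices at distance at least $J_0$ from both ends, where $J_0$ is large and $J\gg J_0$. For these, $g_j\Bc^+$ lies within $O(r_j)$ of $c(s_j)0$. The arc $c([-1/J_0,L+1/J_0])0$ is bi-Lipschitz and embeds in $O/D$. Hence these sets lie in $O$, miss their nontrivial $D$-translates, and are disjoint when the indices differ by more than some constant $k_0$. When $2\le|i-j|\le k_0$ they are disjoint because $g_i^{-1}g_j$ is close to $u^{j-i}$. The remaining sets $U_j$ are finitely many fixed members of the half-chains. Their translates miss $c([0,L])0$, and the middle sets converge to this arc as $J\to\infty$.
\end{proof}

\section{Finitely generated subgroups}\label{sec:fg}

We now choose the group $Q$, and hence $N$ and $n_0=4N$. We use two results on computation. One is Kleene's recursion theorem, by which a program may use its own index. The other is the following form of Higman's theorem.

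\begin{thm}[Birget--Ol'shanskii--Rips--Sapir {\cite[Theorem 1.1]{BORS}}]\label{thm:bors}
A finitely generated group with solvable word problem embeds without distortion in a finitely presented group with solvable word problem.
\end{thm}

Let $\F$ be free of rank two. A \emph{program} is a Turing machine which maintains a sequence of subgroups of $\F$, initially trivial, by means of an extra instruction called a \emph{proposal}. A proposal lists finitely many new generators for finitely many of the subgroups, each of the form $w_0v_1^Mw_1\cdots v_k^Mw_k$, where $v_i,w_i\in\F$ and $M$ is a symbol. When a proposal is made at time $t$, we substitute $M=t^2$. It is accepted, and the machine is told $M$, if no subgroup gains a new element of length at most $t$. Otherwise nothing changes.

Index the pairs consisting of a program and one of its subgroups by $j\in\Z$. Let $R^j<\F$ be the union of the successive values of this subgroup. Membership in $R^j$ is decidable uniformly in $j$, since for a word of length $t$ it is enough to run the program for $t$ steps.

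\begin{cor}\label{cor:univ}
There are a finitely presented group $Q>\F$ and finitely generated subgroups $B^j<Q$ with $B^j\cap\F=R^j$. There is an algorithm which, given $j$ and $q\in Q$, decides whether $q\in B^j\F$, and if so finds $f\in\F$ with $q\in B^jf$.
\end{cor}
\begin{proof}
Let $E=\F*\langle s\rangle$ act on $\bigsqcup_jR^j\backslash\F$, where $s$ sends the base point $p_j$ to $p_{j+1}$ and fixes all other points. The stabilizer $R$ of $p_0$ has decidable membership problem. So the HNN extension $L=\langle E,z\mid[z,R]=1\rangle$ has solvable word problem. Embed $L$ in $Q$ by Theorem \ref{thm:bors}. As $L$ is undistorted, membership in $L$ is decidable.

Put $B=z^{-1}Ez$ and $B^j=s^{-j}Bs^j$. By Britton's lemma $B\cap E=R$, and so $B^j\cap\F=R^j$. By the same lemma we can decide whether $s^jq\in BE$, and if so find $y\in E$ with $s^jq\in By$. Then $q\in B^jf$ if and only if $p_0y=p_jf$.
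\end{proof}

Apply Section \ref{sec:chains} to this $Q$. Call a configuration \emph{reduced} if it has exactly one orbit of sites of each type and one orbit of lines of each type. To obtain one, take a chain of three sites for every triple of successive steps, and move these chains into disjoint small balls by elements of $\Gamma$. Then splice the lines of each type into a path. The middle sites of the chains ensure that all sites of a given type become equivalent. Call the resulting group $D_0$. Fix a line $\ell_0$, and a site $\sigma_e=(e,c_eF_e)$ of each type. For any later configuration put $R_e=F_e\cap c_e^{-1}Dc_e$.

Fix a program with one subgroup for each step $e$. Put $B_e=\phi_e^{-1}(B^j)$, where $j$ is the index of that subgroup. By Proposition \ref{prop:steps}(2), \emph{the group $B_e$ is finitely generated}. For a reduced configuration with $R_e\subset B_e$, and a site $\sigma=d\sigma_e$, we may define $B_\sigma=(dc_e)B_e(dc_e)^{-1}$.

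We need a way to enlarge the free region. A \emph{tube} of type $e$ is a rational set $T\subset\Omega(K_e)$ such that $T^\circ$ is connected and meets $c_e^{-1}\Phi(\sigma_e)$, and
\begin{equation}\label{eq:tube}
bT\cap\big(F_eC_e\cup T\cup\{\text{earlier tubes of type }e\}\big)=\emptyset\qquad\text{for all }b\in B_e\setminus F_e.
\end{equation}
To \emph{drill} it is to remove $dc_eT^\circ$ from $U(d\sigma_e)$ for every $d\in D$. The result is again a configuration.

In a reduced configuration obtained from the initial one by our operations, $c_e^{-1}\Phi(\sigma_e)$ is the union of $F_eC_e^\circ$ and the $R_e$-translates of the open tubes. So Proposition \ref{prop:steps}(3) and \eqref{eq:tube} give $b\Phi(\sigma)\subset U(\sigma)$ whenever $b\in B_\sigma$ and $b\sigma\ne\sigma$. Also $U(\sigma')\subset\Phi(\sigma)$ for $\sigma'\ne\sigma$, apart from at most two points. Call $h=b_1\cdots b_kd$ a \emph{reduced word} if $k\ge1$, $d\in D$, $b_i\in B_{\sigma_i}$, $b_i\sigma_i\ne\sigma_i$ and $\sigma_i\ne\sigma_{i+1}$. The usual ping-pong argument, as in Maskit's combination theorem \cite{Ma}, gives
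\begin{equation}\label{eq:pp}
hO\subset U(\sigma_1),\quad\text{and hence}\quad hO\cap O=\emptyset,\qquad\text{for every reduced word }h.
\end{equation}

\begin{lem}\label{lem:dense}
Suppose that $B_e\cap F_e=R_e$ for every $e$, and let $W\subset\Sph$ be open and nonempty. After drilling at most one tube, $hW$ meets the free region for some $h$ in the group generated by $D$ and the $B_\sigma$.
\end{lem}
\begin{proof}
Suppose not, and take $W$ connected. By Lemma \ref{lem:free} each $hW$ lies in a single $U(\sigma)$. Conjugate so that $\sigma=(e,F_e)$, and let $\Psi$ be the closure of $\Phi(\sigma)$ in $\Omega(K_e)$. The sets $b\Psi$, for $b\in B_e/R_e$, are pairwise disjoint and locally finite in $\Omega(K_e)$.

Suppose that some point of $hW\cap\Omega(K_e)$ lies in none of them. Follow a path in $\Omega(K_e)$ from this point until it first meets one, say $b\Psi$, and continue slightly into $b\Phi(\sigma)$. Perturb the path so that it embeds in $\Omega(K_e)/K_e$. A thin rational neighborhood of its translate by $b^{-1}$ is a tube. After drilling it, $b^{-1}hW$ meets the free region, contrary to our assumption.

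Thus the connected set $hW\cap\Omega(K_e)$ lies in a single $b\Psi$. Here $b\notin R_e$, because $hW$ misses $\Phi(\sigma)$. The set $b^{-1}hW$ meets $\Phi(\sigma)$, so it lies in $U(\sigma')$ for some $\sigma'\ne\sigma$. Iterating and using \eqref{eq:pp}, we get elements $h_k$ and sites $\sigma_k\ne\sigma_k'$ with
$$h_kO\subset U(\sigma_k),\qquad h_kW\subset U(\sigma_k'),\qquad h_kh_l^{-1}O\cap O=\emptyset\quad(k\ne l).$$

Multiply the $h_k$ on the left by elements of $D$, so that they take a base point $p$ of the symmetric space into a Dirichlet domain of $D$. They are distinct, so after passing to a subsequence $h_kp\to\xi\in\Omega(D)$, and $h_k\to\xi$ pointwise on the complement of one point of $\Sph$. Both $U(\sigma_k)$ and $U(\sigma_k')$ therefore approach $\xi$. By local finiteness we may assume that the two sites are constant. They are then the sites of a line, with stabilizer $\langle\tau\rangle$ in $\Gamma$.

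Choose $m_k$ so that the points $\tau^{m_k}h_kp$ project to a bounded segment of the axis of $\tau$. If they were unbounded, the same argument would give a point, other than an end, in both of the $\tau$-invariant sets $cU_e$ belonging to these sites. This contradicts Proposition \ref{prop:steps}(5). Hence $h_kh_l^{-1}\in\langle\tau\rangle$ for some $k\ne l$, contradicting Lemma \ref{lem:free}.
\end{proof}

\begin{remark}\label{rem:eff}
The hypotheses of our operations can be confirmed by a machine whenever they hold. Inclusions and intersections between $\Gamma$-translates of rational sets are decidable, since the matrix entries are algebraic. Call an open set \emph{listable} if its rational subsets can be enumerated. For $K=K_e$, give the machine a rational set $C$ with $KC^\circ=\Omega(K)\supset C$, and the finite set of $k$ with $kC\cap C\ne\emptyset$. Then $\Omega(K)$ is listable, and for rational $T,T'\subset\Omega(K)$ the machine can find all $k$ with $kT\cap T'\ne\emptyset$.

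By induction on the operations, using the set $\mathcal D$ and \eqref{eq:ball}, the same holds for $D$. By the same induction the machine can compute, for a rational $T\subset\Omega(D)$, a finite list containing all $\sigma$ with $U(\sigma)\cap T\ne\emptyset$. Each $\Phi(\sigma)$ is listable. The conditions for handles, splices and chains thus reduce to finitely many inclusions of compact sets in listable open sets. For a given system of splices $c^+\tau_x^M(c^-)^{-1}$, the machine can also compute $M_0$ such that all $M\ge M_0$ are valid.

To check \eqref{eq:tube} one must decide, for finitely many $k\in K_e$, membership in $F_e$, $B_e$ and $B_eF_e$. The group $F_e$ is quasiconvex. Corollary \ref{cor:univ} decides the other two questions, provided that the program proposes only elements of $\phi_e(F_e)$ for its $e$th subgroup, as ours will.
\end{remark}

We can now prove the main theorem.

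\begin{mainthm}
For $n\ge n_0$, every uniform lattice $\Gamma$ in $\mathrm{SO}_0(n,1)$, $\mathrm{PU}(n,1)$ or $\mathrm{PSp}(n,1)$ has a finitely generated subgroup $H$ of infinite index such that the action on $H\backslash\Gamma$ is faithful and highly transitive.
\end{mainthm}

\begin{proof}
We describe a program which builds reduced configurations with groups $D_0\le D_1\le\cdots$, and keeps its $e$th subgroup equal to $\phi_e(R_e)$. By the recursion theorem, the groups $B_e$ which it uses may be those defined by the program itself. We will take
$$H=\langle D_0,\ c_eB_ec_e^{-1}:e\text{ a step}\rangle,$$
which is finitely generated. Let $\tau$ generate the stabilizer of $\ell_0$ in $\Gamma$.

\medskip\noindent\emph{Splicing.} Suppose we have a configuration obtained from a reduced one by adding handles and then chains. Handles do not change the groups $R_e$, by Lemma \ref{lem:glue}. To make it reduced again, splice the orbits of lines of each type into a path, using the same exponent $M$ for all splices. The new sites of the chains have trivial stabilizers. So by Lemma \ref{lem:glue} the new $R_e$ is generated by the old one and finitely many explicit words $w_0v_1^Mw_1\cdots v_k^Mw_k$ in $F_e$. These come from loops in the finite graph whose vertices are the orbits of sites of type $e$ and whose edges are given by the splices. The program waits until time $M_0$, and then proposes the images of these words repeatedly until they are accepted.

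They are eventually accepted. Indeed, the balls $\Delta_i^\pm$ can be taken of diameter $O(e^{-cM})$. The same bound holds for their $D$-translates, since $D$ is uniformly Lipschitz on compact subsets of $\Omega(D)$. Every element of $D'\setminus D$ maps a fixed open set into such a translate, so its word length is at least $c'M-C$. Hence every new element of $\phi_e(R_e)$ has length at least $c''M-C'$, which exceeds $t=\sqrt M$ for large $t$. The splices of the initial configuration are made in the same way.

\medskip\noindent\emph{Tasks.} Suppose that $x_1,\dots,x_k\in\Gamma$ lie in distinct cosets $Dx_i$, that the same holds for $y_1,\dots,y_k$, and that $x_i\xi,y_i\eta\in O$ for some $\xi,\eta\in\Sph$ and all $i$. Nontrivial elements of $\Gamma$ have nowhere dense fixed sets, so we may assume that these $2k$ points lie in distinct $D$-orbits. Let $\gamma\in\Gamma$ map the complement of a small ball about $\eta$ into a small ball about $\xi$. Then the elements $x_i\gamma y_i^{-1}$ form a system of handles, which we call \emph{handles for $(x_i),(y_i)$}.

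The program runs through a list of all tasks of the following two kinds.
\begin{enumerate}
\item Given $(x_i),(y_i)\in\Gamma^k$, search for finitely many tubes and elements $h_i,h_i'$ of the group generated by $D$ and the $B_\sigma$, together with one of the following: a coincidence among the cosets $Dh_ix_i$, a coincidence among the cosets $Dh_i'y_i$, or handles for $(h_ix_i),(h_i'y_i)$ in the drilled configuration.
\item Given $\gamma\ne1$, search for a conjugate $\gamma'$ of $\gamma$ and handles for $(1,\gamma'),(1,\tau)$.
\end{enumerate}
If a coincidence is found, the program passes to the next task. Otherwise it drills the tubes and adds the handles. For each handle $g$ in turn, it then finds and adds a chain from $\ell_0$ to $g\ell_0$, by Lemma \ref{lem:chain}. Finally it splices, using lines of these chains and old lines as orbit representatives. All of these searches are possible by Remark \ref{rem:eff}.

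Every search terminates. If a search of the first kind ran forever, the program would make no further proposal, and so $B_e\cap F_e$ would equal the current $R_e$. Applying Lemma \ref{lem:dense} repeatedly to smaller and smaller open sets, we would then find tubes and elements with $h_ix_i\xi,h_i'y_i\eta\in O$ for all $i$. This gives a coincidence or a system of handles, so the search would have stopped.

For a task of the second kind, conjugate $\gamma$ so that it moves a point of a small ball in $O$ to a different point of that ball. If the ball is disjoint from its $D$-translates, then $\gamma'\notin D$. Also $\tau\notin D$, and $\tau O\cap O\ne\emptyset$ by Lemma \ref{lem:free}. So the handles exist.

\medskip\noindent\emph{The group $H$ contains every $D_m$.} Let $H'\le D_{m+1}$ be generated by $D_m$ and the stabilizers of the sites $\sigma_e$ in $D_{m+1}$. These stabilizers lie in the groups $c_eB_ec_e^{-1}$, so it suffices to show that $H'=D_{m+1}$.

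Let $\mathcal S$ be the set of $H'$-translates of the sites and lines of the $m$th configuration. If a line is in $\mathcal S$, then so are its sites. Conversely, let $\ell'$ be a line of the new configuration having $\sigma_e$ as its first (or second) site. As the old configuration is reduced, it has a line $\ell$ of the same type with first (or second) site $\sigma_e$. The element of $D_{m+1}$ taking $\ell$ to $\ell'$ fixes $\sigma_e$, so $\ell'\in\mathcal S$. Thus $\mathcal S$ is closed under incidence.

It follows that $\mathcal S$ contains all lines of the new chains, including the lines $g\ell_0$. Each handle and each splice therefore carries a line of $\mathcal S$ to another of the same type. The group $H'$ is transitive on the lines of $\mathcal S$ of a given type, and $D_{m+1}$ acts freely on lines. So the handles and splices lie in $H'$, as required.

\medskip\noindent\emph{The index is infinite.} Put $D_\infty=\bigcup D_m$. The group $B_e\cap F_e$ is the union of the successive groups $R_e$, so an element of $B_\sigma$ fixing $\sigma$ lies in $D_\infty$. Hence every element of $H\setminus D_\infty$ is a reduced word for one of the configurations. By \eqref{eq:pp} and Lemma \ref{lem:free}, no power of $\tau$ is such a word. No nontrivial power lies in $D_\infty$, which acts freely on lines. Therefore $H\cap\langle\tau\rangle=1$.

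\medskip\noindent\emph{The action is highly transitive and faithful.} Suppose that the cosets $Hx_i$ are distinct, and so are the cosets $Hy_i$. The corresponding task finds no coincidence. So $h_ix_i\gamma(h_i'y_i)^{-1}\in H$ for some $\gamma$ and all $i$, which means that $Hx_i\gamma=Hy_i$. Finally let $\gamma\ne1$. Its task gives a conjugate $\gamma'$ such that the pairs $(H,H\gamma')$ and $(H,H\tau)$ lie in one orbit. Since $\tau\notin H$, we get $\gamma'\notin H$, and so $\gamma$ acts nontrivially.
\end{proof}

\begin{remark}
The constant $n_0$ depends on the group $Q$ of Corollary \ref{cor:univ} and on the finite cover in Lemma \ref{lem:rips}, and we have not estimated it. Cocompactness is used to make the linear systems in Proposition \ref{prop:perturb} and the set of steps finite. The proof does not treat nonuniform lattices, small dimensions, or higher rank. By \cite{GSS}, some restriction on the dimension is necessary.
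\end{remark}

\end{document}
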